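\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\rr}{{\mathbb{R}}}
\newcommand{\rd}{{\rr^3}}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Id}{\mathbf{I}}
\newcommand{\indiq}{\mathbf{1}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\vip}{\vskip.13cm}

\begin{document}

\title[Shear flow for Maxwell molecules]{Uniform shear flow for Maxwell molecules at arbitrary shear rate: a sharp criterion for self-similarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

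\begin{abstract}
We study the Boltzmann equation for Maxwell molecules, with or without cutoff, under a constant deformation of arbitrary size. For small deformations, solutions are known to become self-similar at the scale of the thermal velocity. We give a necessary and sufficient condition for this to happen. When it holds, a unique profile attracts all solutions with finite energy, and we determine which of its moments are finite. When it fails, every rescaled solution collapses to a Dirac mass. For Truesdell's simple shear flow, the condition fails at all large shear rates. Two obstacles have to be removed: (i) the deformation destroys Tanaka's contraction; (ii) energy may escape to infinity after rescaling. For (i), we show that the rotated coupling used by Fournier and Guillin for the Landau equation satisfies a matrix identity, which yields a contraction for every deformation. For (ii), we show that the existence of a profile with finite energy is equivalent to that of a Lyapunov function of degree larger than two.
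\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The equation}
We consider
\begin{equation}\label{be}
\partial_t f_t(v)+\mathrm{div}_v\big(Av\,f_t(v)\big)=Q(f_t,f_t)(v),\qquad v\in\rd,
\end{equation}
where $A$ is a real $3\times3$ matrix and $Q$ is Boltzmann's collision operator for Maxwell molecules. The main example is the {\it simple shear} $Av=Kv_2e_1$, with $K>0$. In this case $f_t(v+Ax)$ solves the inhomogeneous Boltzmann equation and describes a gas with a linear velocity profile.

Truesdell \cite{tr} and Galkin \cite{ga} found that the second moments solve a closed linear system, and that the temperature of the sheared gas grows exponentially. This raises a natural question: does the velocity, divided by the thermal velocity, have a nontrivial limit law? The answer is known to be positive when $A$ is small \cite{jnv,bnv,ke,dl}. Our goal is to answer the question for every $A$.

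\subsection{Notation}
Let $\cP$ be the set of centered probability measures on $\rd$ with a finite second moment. For $f\in\cP$, we put
$$
m_p(f)=\int|v|^pf(dv),\qquad P(f)=\int v\otimes v\,f(dv),\qquad \hat f(k)=\int e^{ik\cdot v}f(dv).
$$
The image of $f$ by $v\mapsto av$ is $f^{[a]}$, and $\cH(f,g)$ is the set of couplings of $f$ and $g$. We write $\|A\|$ for the operator norm and $A^*$ for the transpose.

For $x\in\rd$ and $\theta\in(0,\pi/2]$, let $x^\theta$ be uniformly distributed on the circle of vectors of length $|x|$ making the angle $\theta$ with $x$, and let $x_\pm=(x\pm x^\theta)/2$. Then $x_++x_-=x$, $|x_+|=\cos(\theta/2)|x|$, $|x_-|=\sin(\theta/2)|x|$, and
\begin{equation}\label{circ}
\E[x^\theta]=x\cos\theta,\qquad \E[x^\theta\otimes x^\theta]=x\otimes x+\tfrac12\sin^2\theta\,\big(|x|^2\Id-3x\otimes x\big).
\end{equation}
A collision of $v$ with $v_*$ turns $v$ into $v'=(v+v_*+(v-v_*)^\theta)/2$. The restriction $\theta\le\pi/2$ is the usual symmetrization. Throughout, the angular kernel is a measurable function
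$$
b:(0,\pi/2]\to(0,\infty)\quad\hbox{with}\quad\int_0^{\pi/2}\theta\,b(\theta)d\theta<\infty.
$$
This covers Grad's cutoff, where $b$ is integrable, and true Maxwell molecules, where $b(\theta)\sim c\,\theta^{-3/2}$. For $\Phi$ depending on $\theta$ and on the point of the circle, we set
$$
\langle\Phi\rangle=\int_0^{\pi/2}\E[\Phi]\,b(\theta)d\theta,\qquad\hbox{and}\qquad\kappa=\tfrac14\langle\sin^2\theta\rangle.
$$

\subsection{Well-posedness and stability}

\begin{defi}
A weak solution to \eqref{be} is a weakly continuous family $(f_t)_{t\ge0}$ in $\cP$, with $m_2(f_t)$ locally bounded, such that for all $\varphi\in C^1_b(\rd)$ and $t\geq0$,
\begin{equation}\label{wf}
\int\varphi\,df_t=\int\varphi\,df_0+\int_0^t\!\!\iint\Big[Av\cdot\nabla\varphi(v)+\big\langle\varphi(v')-\varphi(v)\big\rangle\Big]f_s(dv)f_s(dv_*)ds.
\end{equation}
A profile is a measure $G\in\cP\setminus\{\delta_0\}$ such that $(G^{[e^{ct}]})_{t\ge0}$ is a weak solution for some $c\in\rr$.
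\end{defi}

Centering is no restriction, since one may subtract the mean, which solves $m'=Am$. Truesdell's equations read $(d/dt)P(f_t)=\cT P(f_t)$, where, for $P$ symmetric,
$$
\cT P=AP+PA^*+\kappa\big((\Tr P)\Id-3P\big).
$$
As recalled in Section \ref{secex}, $\cT$ has a simple real eigenvalue $2\beta$, and its other eigenvalues have smaller real parts. There are positive definite matrices $\Sigma$ and $S$ with
\begin{equation}\label{pf}
\cT\Sigma=2\beta\Sigma,\qquad \Tr(S\,\cT P)=2\beta\,\Tr(SP)\ \hbox{ for all }P,\qquad \Tr\Sigma=\Tr(S\Sigma)=1.
\end{equation}
Thus the thermal velocity grows like $e^{\beta t}$. Every profile has $c=\beta$ and a covariance proportional to $\Sigma$. We call it {\it normalized} if $P(G)=\Sigma$. We put $\sigma(k)=\Sigma k\cdot k$, $\cE(f)=\Tr(SP(f))$ and
$$
\cW_S^2(f,g)=\inf_{R\in\cH(f,g)}\int S(v-w)\cdot(v-w)\,R(dv,dw).
$$

\begin{thm}\label{mr1}
Let $A$ be any matrix. For each $f_0\in\cP$, \eqref{be} has a unique weak solution. Any two weak solutions satisfy
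$$
\cW_S(f_t,g_t)\le e^{\beta t}\,\cW_S(f_0,g_0)\quad\hbox{for all }t\ge0.
$$
There is at most one normalized profile, and it is even.
\end{thm}

For $A=0$, the inequality is Tanaka's theorem \cite{t}. The factor $e^{\beta t}$ is optimal, as the choice $g_t=\delta_0$ shows.

\subsection{Self-similarity}
For $p>0$, let $\cC_p$ be the set of functions on $\rd$ that are positively homogeneous of degree $p$, and positive and $C^1$ outside the origin. We define
\begin{gather*}
\cL h(k)=A^*k\cdot\nabla h(k)+\big\langle h(k_+)+h(k_-)-h(k)\big\rangle,\\
\lambda(p)=\inf_{h\in\cC_p}\ \sup_{|k|=1}\frac{\cL h(k)}{h(k)}\in(-\infty,\infty].
\end{gather*}
One may think of $\lambda(p)$ as the growth rate of the $p$-th moment carried by a few very fast particles. We will see that $\lambda$ is convex and that $\lambda(2)=2\beta$. We finally set
$$
p_A=\sup\big(\{2\}\cup\{p>2:\lambda(p)<p\beta\}\big)\qquad\hbox{and}\qquad\beta_*=\inf_{0<p\le2}\frac{\lambda(p)}p\le\beta.
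$$
Here is our main result.

\begin{thm}\label{mr2}
Let $A$ be any matrix and $(f_t)_{t\ge0}$ a weak solution with $f_0\ne\delta_0$. Let $g_t=f_t^{[a_t]}$ with $a_t=e^{-\beta t}\cE(f_0)^{-1/2}$, so that $P(g_t)\to\Sigma$.

\vip
(i) If $p_A>2$, there is a normalized profile $G$, and $\cW_S(g_t,G)$ decreases to $0$. If moreover $m_p(f_0)<\infty$ for some $p>2$, there are $C,\e>0$ such that $|\hat g_t(k)-\hat G(k)|\le Ce^{-\e t}|k|^2$ for all $t$ and $k$.

\vip
(ii) If $p_A=2$, there is no profile, and $g_t$ converges weakly to $\delta_0$.

\vip
(iii) In case (i), for $p>2$, we have $m_p(G)<\infty$ if and only if $p<p_A$. Furthermore, $p_A<\infty$ unless $A+A^*$ is a multiple of $\Id$.
\end{thm}

In case (ii), a vanishing fraction of the particles carries almost all the energy. The next result gives the speed of the others.

\begin{thm}\label{mr3}
Let $(f_t)_{t\ge0}$ be a weak solution and let $V_t$ have law $f_t$.

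\vip
(i) For each $c>\beta_*$, $e^{-ct}|V_t|\to0$ in probability.

\vip
(ii) If $b$ is integrable and $f_0$ has a density, $t^{-1}\log|V_t|\to\beta_*$ in probability.
\end{thm}

\subsection{Simple shear}
Both cases of Theorem \ref{mr2} occur for every kernel.

\begin{thm}\label{mr4}
Let $Av=Kv_2e_1$ with $K>0$, so that $\beta(2\beta+3\kappa)^2=\kappa K^2$.

\vip
(i) We always have $p_A<\infty$. If $K\le\kappa+2\beta$, then $p_A>4$.

\vip
(ii) For all $K\ge1$ and $p\in(0,1]$,
$$
\beta_*\le\Big(\frac12+\frac2p\big\langle\sin^p(\theta/2)\big\rangle\Big)K^{p/(1+p)}.
$$
Consequently, for all $K$ large enough, $\beta_*<\beta$ and $p_A=2$: no self-similar solution has a finite positive energy.
\end{thm}

As $K\to\infty$, the thermal rate $\beta$ is of order $K^{2/3}$. In contrast, $\beta_*=O(K^{1/3+\e})$ for true Maxwell molecules and every $\e>0$. Under cutoff, the choice $p=1/\log K$ gives $\beta_*=O(\log K)$.

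Three points are left open. We do not show that $\{K:p_A>2\}$ is an interval. We do not identify a limit shape at a smaller scale when $p_A=2$. Without cutoff, we only prove the upper bound in Theorem \ref{mr3}.

\subsection{References on shear flows}
The Cauchy problem goes back to Cercignani \cite{ce}. James, Nota and Vel\'azquez \cite{jnv} constructed profiles for small $A$ and integrable $b$. Bobylev, Nota and Vel\'azquez \cite{bnv} proved uniqueness and exponential convergence, still for small $A$, for data with a moment of order larger than $2$. Kepka \cite{ke} removed the cutoff, and Duan and Liu \cite{dl} obtained smooth profiles for small shear rates. See \cite{nv} for a survey and \cite{cgn} for such flows for the Landau equation. To our knowledge, all previous results on profiles for \eqref{be} need a smallness condition, and it was not known whether it could be removed.

\vip
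In the physics literature, the rescaled distribution is expected to reach a stationary form, with an algebraic tail, at every positive shear rate. See Garz\'o and Santos \cite{gs}, and Acedo, Santos and Bobylev \cite{asb} for a two-dimensional model with grazing collisions. Theorem \ref{mr4} shows that the first expectation is wrong for large $K$. It confirms that a profile always has some infinite moments. By Theorem \ref{mr2}, a profile exists as soon as one rescaled solution has a bounded fourth moment. The computations of \cite{sg}, which we do not use, indicate that for true Maxwell molecules this holds up to $K\approx20\kappa$.

\vip
The form of the criterion and of $\beta_*$ is familiar for branching random walks and smoothing transforms, see Biggins \cite{bi1,bi2} and Durrett and Liggett \cite{dli}. Similar exponents govern radial or scalar Maxwell models, see Bobylev, Cercignani and Gamba \cite{bcg} and Buraczewski, Kolesko and Meiners \cite{bkm}. Multidimensional smoothing transforms are studied by Bassetti and Matthes \cite{bm}. We were guided by these works but use none of their results.

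\subsection{Scheme of the proofs}
Our starting point is an idea of Fournier and Guillin \cite{fg}. To compare two systems of Landau type, they rotate the noise of one system so as to align it with that of the other. For Maxwell molecules, the distance then decreases, and an inequality of Rousset \cite{r} turns the dissipation into convergence to equilibrium. The corresponding coupling for the Boltzmann equation comes from Tanaka \cite{t} and Rousset \cite{r}.

In these works, the distance is Euclidean, and a deformation does not preserve it. We observe that the rotated coupling controls the whole covariance matrix of the difference. This matrix solves Truesdell's equations, up to a nonpositive term. Pairing with $S$ gives a contraction for every $A$, and Rousset's argument shows that the dissipation vanishes only between dilates. This yields uniqueness and evenness of the profile. It also yields existence and convergence, provided no energy escapes to infinity.

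A function $h\in\cC_p$ with $p>2$ and $\cL h<p\beta h$ prevents this escape. Conversely, we build such a function from any profile, by averaging the dilates of $1-\hat G$. The evenness of $G$ gives the sign needed there. The collapse and Theorem \ref{mr3} rely on a branching representation of $\hat f_t$.

\subsection{Plan of the paper}
Section \ref{secex} contains the Cauchy theory and the branching representation. In Section \ref{secmain}, we build the coupling and prove Theorem \ref{mr1}. Section \ref{secmom} concerns $\lambda$ and the moments. The three points of Theorem \ref{mr2} are proved in Sections \ref{secconv}, \ref{seccol} and \ref{sectail}. Theorems \ref{mr3} and \ref{mr4} are proved in Sections \ref{secspeed} and \ref{secshear}.

\section{Existence and Fourier transform}\label{secex}

We first justify \eqref{pf}. The matrix $P_t=e^{t\cT}P_0$ satisfies
$$
P_t=e^{-3\kappa t}e^{tA}P_0e^{tA^*}+\kappa\int_0^te^{-3\kappa(t-s)}(\Tr P_s)\,e^{(t-s)A}e^{(t-s)A^*}ds.
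$$
Iterating this formula, we see that for $t>0$, $e^{t\cT}$ maps each nonzero nonnegative matrix to a positive definite one. The Perron--Frobenius theorem for cones \cite[Chapter 1]{bp} gives the stated spectral properties. In particular, $e^{-2\beta t}P_t$ tends to $\Tr(SP_0)\Sigma$ exponentially fast.

\vip
If $(f_t)$ solves \eqref{be}, then $(f_t^{[e^{-ct}]})$ solves \eqref{be} with $A-c\Id$ in place of $A$. This change replaces $\beta$, $\beta_*$ and $\lambda(p)$ by $\beta-c$, $\beta_*-c$ and $\lambda(p)-cp$, and does not affect $\Sigma$, $S$ and $p_A$. {\it We may thus assume that $\beta=0$ whenever convenient.} Profiles are then stationary solutions, and $\cE(f_t)$ is constant.

\vip
We approximate $b$ by the integrable kernels $b_n=c_nb\indiq_{\{\theta>1/n\}}$,where $c_n\to1$ is chosen so that $\kappa$ is unchanged. Hence $\cT$, $\beta$, $\Sigma$ and $S$ do not depend on $n$. The positivity of the kernel is not used in this section or the next one.

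\begin{prop}\label{wp}
For $f_0\in\cP$, there is a unique weak solution, and $P(f_t)=e^{t\cT}P(f_0)$. If $m_p(f_0)<\infty$ for some $p>2$, then $m_p(f_t)$ is locally bounded. The solutions $f^n$ associated with $b_n$ and $f_0$ satisfy $\cW_S(f^n_t,f_t)\to0$ for each $t$.
\end{prop}

\begin{proof}
{\it Step 1.} Let $f$ be a weak solution with $m_p(f_t)$ locally bounded, for some $p\geq2$. Since $|v'-v|\le\theta|v-v_*|$, truncation and dominated convergence extend \eqref{wf} to all $\varphi\in C^1$ with $|\nabla\varphi(v)|\le C(1+|v|)^{p-1}$.

As noticed by Bobylev \cite{bo}, $k\cdot x^\theta$ and $k^\theta\cdot x$ have the same law. Hence $k\cdot v'$ has the law of $k_+\cdot v+k_-\cdot v_*$. For admissible $F$, the function $\mu_t(k)=\int F(k\cdot v)f_t(dv)$ thus solves, in integrated form,
\begin{equation}\label{proj}
\partial_t\mu_t(k)=A^*k\cdot\nabla\mu_t(k)+\Big\langle\iint F(k_+\cdot v+k_-\cdot v_*)f_t(dv)f_t(dv_*)-\mu_t(k)\Big\rangle.
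\end{equation}
For $F(x)=x^2$, this is $\partial_t\mu_t=\cL\mu_t$. By \eqref{circ}, $\cL$ maps the quadratic form of $P$ to that of $\cT P$, so that $P(f_t)=e^{t\cT}P(f_0)$. For $F(x)=e^{ix}$, we find
\begin{equation}\label{four}
\partial_t\hat f_t(k)=A^*k\cdot\nabla\hat f_t(k)+\big\langle\hat f_t(k_+)\hat f_t(k_-)-\hat f_t(k)\big\rangle.
\end{equation}

{\it Step 2.} If $B=\langle1\rangle$ is finite, we write \eqref{be} in Duhamel form along the flow $e^{tA}$, with the loss term $-Bf_t$. The usual Picard iteration in total variation gives a unique solution to this equation, and propagates all finite moments. Since $||v'|^p-|v|^p|\le C\theta(|v|^p+|v_*|^p)$, Step 1 gives $m_p(f_t)\le e^{Ct}m_p(f_0)$, where $C$ depends only on $p$, $A$ and a bound on $\langle\theta\rangle$.

\vip
{\it Step 3.} We follow Toscani and Villani \cite{tv}. Let $f$ be a weak solution for $b$, with the same initial condition as $f^n$. Since $|\nabla\hat f_t(k)|\le m_2(f_t)|k|$, we have
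$$
|\hat f_t(k_+)\hat f_t(k_-)-\hat f_t(k)|\le C\theta\,m_2(f_t)|k|^2.
$$
So $\hat f$ solves \eqref{four} for $b_n$, up to an error bounded by $\e_nm_2(f_t)|k|^2$, where $\e_n=C\int\theta|b-b_n|d\theta\to0$. The function $d_t=\sup_{k\neq0}|k|^{-2}|\hat f_t(k)-\hat f^n_t(k)|$ is locally bounded. We integrate along characteristics and use that $|k_+|^2+|k_-|^2=|k|^2$. With $B_n=\int b_n$, this gives
$$
d_t\le\int_0^te^{(2\|A\|-B_n)(t-s)}\big(B_nd_s+\e_nm_2(f_s)\big)ds.
$$
By Gronwall's lemma, $d_t\le\e_n\int_0^te^{2\|A\|(t-s)}m_2(f_s)ds$, which proves uniqueness.

The same bound, applied to two truncations, shows that $\hat f_t^n$ converges. The moment bounds of Step 2 give a weak limit $f_t\in\cP$ with the announced moments. We can pass to the limit in \eqref{wf}, since the integrand is continuous with linear growth. Finally $P(f_t)=P(f^n_t)$ by Step 1, so the convergence holds for $\cW_S$.
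\end{proof}

When $B=\langle1\rangle<\infty$, we use a branching process, in the spirit of McKean \cite{mk}. It starts from one individual with label $k$. Each label moves according to $\dot k=A^*k$. At rate $B$, an individual with label $k$ is replaced by two individuals with labels $k_+$ and $k_-$, the angle having density $b/B$. Let $k_1(t),\dots,k_{Y_t}(t)$ be the labels at time $t$. Then $Y_t$ is a Yule process, $|k_j(t)|\le e^{\|A\|t}|k|$, and
\begin{equation}\label{tree}
\hat f_{s+t}(k)=\E\Big[\prod_{j\le Y_t}\hat f_s(k_j(t))\Big].
\end{equation}
Indeed, both sides are bounded solutions to the Duhamel form of \eqref{four}.

Let $M_th(k)=\E[\sum_jh(k_j(t))]$. With $U_sh(k)=h(e^{sA^*}k)$ and $\Gamma h(k)=\langle h(k_+)+h(k_-)\rangle$, we have
\begin{equation}\label{dyson}
M_t=e^{-Bt}\sum_{j\ge0}\int_{s_0+\dots+s_j=t}U_{s_0}\Gamma U_{s_1}\cdots\Gamma U_{s_j}\,ds_1\cdots ds_j.
\end{equation}
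Since $\Gamma$ commutes with rotations, it is bounded on $p$-homogeneous functions for the $C^1$ norm on the sphere. Thus $M_t$ preserves $\cC_p$, and $\partial_tM_th=\cL M_th=M_t\cL h$ for $h\in\cC_p$.

\begin{lem}\label{comp}
We do not assume here that $b$ is integrable. Let $f,g$ be weak solutions.

\vip
(i) For $j=1,2$, let $h_j\in\cC_{p_j}$ satisfy $\cL h_j\le\ell_jh_j$. If $|\hat f_0-\hat g_0|\le h_1+h_2$, then $|\hat f_t-\hat g_t|\le e^{\ell_1t}h_1+e^{\ell_2t}h_2$.

\vip
(ii) Assume that $\beta=0$, that $\hat g_0=e^{-\sigma/2}$ and that $P(f_0)\le a^2\Sigma$. Then $t\mapsto\hat g_t(k)$ is nondecreasing and $|1-\hat f_t(k)|\le3(1-\hat g_t(ak))$.
\end{lem}

\begin{proof}
Assume first that $b$ is integrable. By \eqref{tree}, $|\hat f_t-\hat g_t|\le M_t|\hat f_0-\hat g_0|$. Since $M_th_j\le e^{\ell_jt}h_j$, (i) follows.

For (ii), let $W_t=\frac12\sum_j\sigma(k_j(t))$, so that $\hat g_t(ak)=\E[e^{-a^2W_t}]$. Since $\cL\sigma=0$, we have $\E[W_s]=\sigma(k)/2$, and $\hat g_s\ge\hat g_0$ by Jensen's inequality. Then \eqref{tree} gives $\hat g_{s+t}\ge\hat g_t$. Next, $|1-\hat f_0|\le a^2\sigma/2$, whence
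$$
|1-\hat f_t(k)|\le\E[\min(2,a^2W_t)]\le3\,\E[1-e^{-a^2W_t}].
$$

For a general kernel, we apply this to $b_n$ and let $n\to\infty$. In (i), the assumption forces $\langle\theta^{p_j}\rangle<\infty$. Replacing $b$ by $b_n$ changes $\cL h_j/h_j$ by at most $C\int(\theta+\theta^{p_j})|b-b_n|d\theta$, which tends to $0$.
\end{proof}

\section{A central inequality}\label{secmain}

For $x,y\in\rd$, we choose measurably a unit vector $\bn=\bn(x,y)$ orthogonal to both. We describe the two collision circles in frames that differ by a rotation around $\bn$.

\begin{lem}\label{rot}
Let $\alpha$ be uniform on $[0,2\pi]$, and let
\begin{align*}
X&=x\cos\theta+\sin\theta\,\big(\cos\alpha\ \bn\times x+\sin\alpha\,|x|\bn\big),\\
Y&=y\cos\theta+\sin\theta\,\big(\cos\alpha\ \bn\times y+\sin\alpha\,|y|\bn\big).
\end{align*}
Then $X$ and $Y$ have the laws of $x^\theta$ and $y^\theta$. With $z=x-y$, we have $\E[X-Y]=\E[z^\theta]$ and
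$$
\E[(X-Y)\otimes(X-Y)]=\E[z^\theta\otimes z^\theta]-\sin^2\theta\,\big(|x||y|-x\cdot y\big)\,\bn\otimes\bn.
$$
\end{lem}

\begin{proof}
The first claim is clear. Since $z$ is also orthogonal to $\bn$, $z^\theta$ has the law of $z\cos\theta+\sin\theta(\cos\alpha\ \bn\times z+\sin\alpha\,|z|\bn)$. The vector $X-Y$ is given by the same formula, with $|x|-|y|$ in place of $|z|$. The functions $1$, $\cos\alpha$, $\sin\alpha$ are orthogonal, $\E[\sin^2\alpha]=1/2$, and $|z|^2-(|x|-|y|)^2=2(|x||y|-x\cdot y)$.
\end{proof}

For $f,g\in\cP$, with $x=v-v_*$ and $y=w-w_*$, we define
$$
\cD(f,g)=\inf_{R\in\cH(f,g)}\iint\big(|x||y|-x\cdot y\big)R(dv,dw)R(dv_*,dw_*).
$$
The integrand is continuous and nonnegative. So the infimum is attained, and $\cD$ is lower semicontinuous for the weak topology.

\begin{prop}\label{central}
Assume that $\beta=0$ and let $s_0>0$ be the smallest eigenvalue of $S$. For any two weak solutions and all $t\geq 0$,
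$$
\cW_S^2(f_t,g_t)+\kappa s_0\int_0^t\cD(f_s,g_s)ds\le\cW_S^2(f_0,g_0).
$$
\end{prop}

\begin{proof}
By Proposition \ref{wp} and Fatou's lemma, we may assume that $b$ is integrable. Let $R_0$ be optimal for $\cW_S(f_0,g_0)$. We consider the Boltzmann equation on $\rd\times\rd$ in which $(v,w)$ moves with velocity $(Av,Aw)$, and a collision with $(v_*,w_*)$ turns it into
$$
(v',w')=\Big(\frac{v+v_*+X}2,\frac{w+w_*+Y}2\Big).
$$
Here $(X,Y)$ is given by Lemma \ref{rot}, with $x=v-v_*$ and $y=w-w_*$. The Picard iteration gives a solution $R_t$ starting from $R_0$. Its marginals solve \eqref{be}, so that $R_t\in\cH(f_t,g_t)$.

Put $\xi=v-w$, $\xi_*=v_*-w_*$ and $\xi'=v'-w'=(\xi+\xi_*+X-Y)/2$. By Lemma \ref{rot}, the mean of $\xi'\otimes\xi'$ is the one for an ordinary collision of $\xi$ with $\xi_*$, minus $\frac14\sin^2\theta\,(|x||y|-x\cdot y)\bn\otimes\bn$. Since $\xi$ is centered under $R_t$, the matrix $C_t=\int\xi\otimes\xi\,dR_t$ solves
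$$
\frac d{dt}C_t=\cT C_t-\kappa\iint\big(|x||y|-x\cdot y\big)\,\bn\otimes\bn\ R_t(dv,dw)R_t(dv_*,dw_*).
$$
We multiply by $S$ and take the trace. By \eqref{pf}, $(d/dt)\Tr(SC_t)\le-\kappa s_0\cD(f_t,g_t)$. Finally, $\cW_S^2(f_t,g_t)\le\Tr(SC_t)$, with equality at $t=0$.
\end{proof}

The next lemma is the equality case of Rousset's inequality \cite{r}, see also \cite{fg}. We include a proof that needs only second moments.

\begin{lem}\label{rigid}
Let $f,g\in\cP$, with $P(f)$ positive definite. If $\cD(f,g)=0$, then $g=f^{[a]}$ for some $a\ge0$.
\end{lem}

\begin{proof}
Let $(V,W)$ and $(V_*,W_*)$ be independent copies of a minimizing coupling. Almost surely, $V-V_*$ and $W-W_*$ are parallel, with a nonnegative scalar product. Hence $a=\E[V\cdot W]/\E[|V|^2]\ge0$. Let $\xi=W-aV$ and $\xi_*=W_*-aV_*$. Then $\E[V\cdot\xi]=0$ and $(V-V_*)\times(\xi-\xi_*)=0$, that is,
$$
V\times\xi+V_*\times\xi_*=V\times\xi_*+V_*\times\xi.
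$$
Conditioning on $(V,\xi)$ gives $V\times\xi=-\E[V\times\xi]$, whence $V\times\xi=0$. So the right-hand side vanishes, and
$$
0=\tfrac12\E\big[|V\times\xi_*+V_*\times\xi|^2\big]=\E\big[|V\times\xi_*|^2\big]+\sum_{i,j}\E[V_i\xi_j]^2-\E[V\cdot\xi]^2.
$$
The last term is zero. The first one equals $\E[((\Tr P(f))\Id-P(f))\xi\cdot\xi]$, and this matrix is positive definite. Thus $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mr1}]
We may assume that $\beta=0$. Well-posedness and stability follow from Propositions \ref{wp} and \ref{central}. Two normalized profiles $G$ and $G'$ are stationary, so Proposition \ref{central} forces $\cD(G,G')=0$. By Lemma \ref{rigid}, and since $P(G)=P(G')$, we get $G=G'$. As $G^{[-1]}$ is also a normalized profile, $G$ is even.
\end{proof}

\section{The exponent $\lambda$ and the moments}\label{secmom}

We often use the following fact. If $g\le h$ are $p$-homogeneous and $C^1$ outside the origin, and if $g(k)=h(k)$ for some $k\ne0$, then
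\begin{equation}\label{touch}
\cL g(k)\le\cL h(k).
\end{equation}
Indeed, the two gradients coincide at $k$. Let $a_-$ and $a_+$ be the extreme eigenvalues of $(A+A^*)/2$, and let $\gamma(p)=\langle\cos^p(\theta/2)+\sin^p(\theta/2)-1\rangle$.

\begin{lem}\label{lam}
(i) For all $p>0$, $pa_-+\gamma(p)\le\lambda(p)\le pa_++\gamma(p)$.

\vip
(ii) The function $\lambda$ is convex, and $\lambda(2)=2\beta$.

\vip
(iii) For $p>2$, $\lambda(p)<p\beta$ if and only if $p<p_A$. If $p_A>2$, then $\beta_*=\beta$.
\end{lem}

\begin{proof}
We have $\cL|\cdot|^p(k)=pAk\cdot k+\gamma(p)$ for $|k|=1$, which gives the upper bound in (i). For the lower bound, we apply \eqref{touch} at a minimum of $h\in\cC_p$ on the unit sphere. The same argument, with $\sigma$ in place of $|\cdot|^p$, shows that $\lambda(2)=2\beta$, because $\cL\sigma=2\beta\sigma$.

If $h=h_1^\tau h_2^{1-\tau}$ with $\tau\in(0,1)$, Young's inequality applied to the ratios $h(k_\pm)/h(k)$ gives $\cL h/h\le\tau\cL h_1/h_1+(1-\tau)\cL h_2/h_2$. Hence $\lambda$ is convex. Point (iii) follows, since $\lambda(p)-p\beta$ is convex, finite on $[1,\infty)$ and zero at $p=2$.
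\end{proof}

\begin{lem}\label{mom}
Assume that $\beta=0$ and $2<p<p_A$. There is $C_p$ such that every weak solution satisfies $\sup_{t\ge0}m_p(f_t)\le C_pm_p(f_0)$.
\end{lem}

\begin{proof}
By Theorem \ref{mr1} and Fatou's lemma, we may assume that $f_0\neq\delta_0$ has compact support. All the moments of $f_t$ are then locally bounded, and $\mu_t(k)=\int|k\cdot v|^pf_t(dv)$ is $C^1$ in $(t,k)$. We use \eqref{proj} and the inequality
$$
|x+y|^p\le|x|^p+|y|^p+C(|x|^{p-1}|y|+|x||y|^{p-1}).
$$
Since $\langle\theta\rangle<\infty$, we get $\partial_t\mu_t\le\cL\mu_t+Cm_1(f_t)m_{p-1}(f_t)$ on the unit sphere. As $\cE(f_t)$ is constant, $m_1(f_t)\le Cm_p(f_0)^{1/p}$. Also, $m_{p-1}(f_t)\le m_p(f_t)^{1-1/p}$ and $m_p(f_t)\le C\max_{|k|=1}\mu_t(k)$.

Take $h\in\cC_p$ and $\e>0$ with $\cL h\le-\e h$. Let $y=C_1m_p(f_0)$, with $C_1$ so large that $\mu_0<yh$ on the unit sphere. Suppose that there is a first time $t$ at which $\mu_t(k)=yh(k)$ for some unit vector $k$. By \eqref{touch},
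$$
0\le\partial_t\mu_t(k)\le-\e yh(k)+Cm_p(f_0)^{1/p}y^{1-1/p}=y\big(-\e h(k)+CC_1^{-1/p}\big).
$$
This is impossible if $C_1$ is large enough, independently of $f_0$. So $\mu_t\le yh$ for all $t$.
\end{proof}

\section{Convergence to the profile}\label{secconv}

\begin{proof}[Proof of Theorem \ref{mr2}-(i)]
We assume that $\beta=0$ and $p_A>2$, and we only consider solutions with $\cE(f_0)=1$.

\vip
{\it Step 1.} We show that any two such solutions $f,f'$ satisfy $\cW_S(f_t,f'_t)\to0$. By Theorem \ref{mr1} and density, we may assume that $f_0$ and $f_0'$ have compact support. By Lemma \ref{mom}, both trajectories are then relatively compact for $\cW_S$.

By Proposition \ref{central}, $\cD(f_t,f'_t)$ is integrable on $[0,\infty)$. So there are times $t_n\to\infty$ along which it tends to $0$, while $f_{t_n}$ and $f'_{t_n}$ converge for $\cW_S$ to some $F$ and $F'$. We have $\cD(F,F')=0$ and $P(F)=P(F')=\Sigma$, whence $F=F'$ by Lemma \ref{rigid}. Since $\cW_S(f_t,f'_t)$ is nonincreasing, it tends to $0$.

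\vip
{\it Step 2.} Take $f_0$ with compact support, and $t_n\to\infty$ such that $f_{t_n}$ converges to some $G$ for $\cW_S$. Then $P(G)=\Sigma$. For each $s$, Step 1 with $f'_t=f_{t+s}$ shows that $f_{t_n+s}\to G$. By Theorem \ref{mr1}, this limit is also the value at time $s$ of the solution starting from $G$. Hence $G$ is a normalized profile. Lemma \ref{mom} also gives
\begin{equation}\label{mG}
m_p(G)<\infty\quad\hbox{for all }p\in(2,p_A).
\end{equation}
Step 1 with $f'_t=G$ now proves the convergence for every initial condition.

\vip
{\it Step 3.} Assume that $m_p(f_0)<\infty$, where we may take $2<p<\min(3,p_A)$. Choose $h\in\cC_p$ and $\e>0$ such that $\cL h\le-\e h$ and $\|P(f_s)-\Sigma\|\le Ce^{-\e s}$. By Taylor's formula and Lemma \ref{mom}, $|\hat f_s-\hat G|\le Ce^{-\e s}\sigma+Ch$. As in \cite{bnv}, the two terms can be propagated separately: Lemma \ref{comp}-(i), applied from time $s=t/2$, gives
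$$
|\hat f_t(k)-\hat G(k)|\le Ce^{-\e t/2}(|k|^2+|k|^p).
$$
We use this for $|k|\le e^{\e t/4}$, and the bound $2$ otherwise, to get $|\hat f_t(k)-\hat G(k)|\le Ce^{-\e t/4}|k|^2$.
\end{proof}

\section{Non-existence and collapse}\label{seccol}

\begin{prop}\label{nec}
If there is a profile, then $p_A>2$.
\end{prop}

\begin{proof}
We assume that $\beta=0$ and that the profile $G$ is normalized. It is even by Theorem \ref{mr1}. So $u=1-\hat G$ takes values in $[0,2]$, has a bounded continuous gradient, and by \eqref{four},
\begin{equation}\label{lu}
\cL u(k)=\big\langle u(k_+)u(k_-)\big\rangle\ge0.
\end{equation}
Moreover, $\omega_\e=\sup_{0<|k|\le\e}|k|^{-2}|u(k)-\sigma(k)/2|$ tends to $0$ with $\e$. We write $\bar k=k/|k|$.

\vip
{\it Step 1.} The function $h_\e(k)=\int_\e^\infty u(sk)s^{-3}ds$ is $C^1$ and Lipschitz continuous. Since $\cL$ commutes with dilations, $\cL h_\e(k)=\int_\e^\infty(\cL u)(sk)s^{-3}ds$. We have $u\ge\sigma/4$ near the origin, so \eqref{lu} gives $(\cL u)(sk)\ge cs^4$ for $|k|=1$ and $s$ small. Hence there is $c_0>0$ such that $\cL h_\e\ge2c_0$ on the unit sphere for all small $\e$.

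\vip
{\it Step 2.} We next compare $h_\e$ with
$$
H(k)=|k|^2h_\e(\bar k)-\tfrac12\sigma(k)\log|k|.
$$
Since $h_\e(k)=|k|^2\int_{\e|k|}^\infty u(s\bar k)s^{-3}ds$, the difference $r=h_\e-H$ is
$$
r(k)=|k|^2\int_{\e|k|}^\e\big[u(s\bar k)-\tfrac12\sigma(s\bar k)\big]s^{-3}ds.
$$
Thus $|r(k)|\le\omega_\e|k|^2|\log|k||$ for $|k|\le1$. On the unit sphere, $r=0$ and $|\nabla r|\le\omega_\e$. For $|k|=1$, we deduce that
$$
|\cL r(k)|\le\omega_\e\Big(\|A\|+\Big\langle\sum_\pm|k_\pm|^2\big|\log|k_\pm|\big|\Big\rangle\Big)\le C\omega_\e.
$$
We now fix $\e$ so small that $\cL H\ge c_0$ on the unit sphere.

\vip
{\it Step 3.} We have $H=-\sigma L/2$, where $L(k)=\log|k|-2h_\e(\bar k)/\sigma(\bar k)$. For $\delta\in(0,1)$, the function $h=\sigma e^{\delta L}$ belongs to $\cC_{2+\delta}$, and
$$
h=\sigma-2\delta H+\rho,\qquad\hbox{with}\quad\rho=\sigma\,(e^{\delta L}-1-\delta L).
$$
On the unit ball, $L\le C$, $|L|\le C+|\log|k||$ and $|\nabla L|\le C/|k|$. Hence $|\nabla\rho|\le C\delta^2$ there, and $\rho(0)=0$. Since $\langle\theta\rangle<\infty$, this gives $|\cL\rho|\le C\delta^2$ on the unit sphere. Recalling that $\cL\sigma=0$, we find $\cL h\le-2c_0\delta+C\delta^2$ on the unit sphere. So $\lambda(2+\delta)<0$ for $\delta$ small.
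\end{proof}

\begin{proof}[Proof of Theorem \ref{mr2}-(ii)]
Let $\beta=0$ and $p_A=2$. There is no profile by Proposition \ref{nec}. Let $F_t$ be the solution with $\hat F_0=e^{-\sigma/2}$. Its second moment is constant, and $\hat F_t(k)$ is nondecreasing by Lemma \ref{comp}-(ii). Thus $F_t$ converges weakly to some $F\in\cP$. Letting $t\to\infty$ in \eqref{wf} written between $t$ and $t+1$, we see that $F$ is stationary. It is not a profile, so $F=\delta_0$. By Lemma \ref{comp}-(ii) again, the Fourier transform of any weak solution tends to $1$ pointwise.
\end{proof}

\section{Tails of the profile}\label{sectail}

\begin{proof}[Proof of Theorem \ref{mr2}-(iii)]
We assume that $\beta=0$, and we consider independent $V,V_*$ with law $G$.

\vip
{\it Step 1.} In view of \eqref{mG}, the first claim reduces to showing that $m_p(G)<\infty$ implies $\lambda(p)<0$, for $p>2$. The function $h_p(k)=\E[|k\cdot V|^p]$ belongs to $\cC_p$. With $X=k_+\cdot V$ and $Y=k_-\cdot V_*$, \eqref{proj} gives
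$$
\cL h_p(k)=-\big\langle\E[|X+Y|^p-|X|^p-|Y|^p]\big\rangle.
$$
Since $G$ is even,
$$
\E[|X+Y|^p]=\tfrac12\E[|X+Y|^p+|X-Y|^p]\ge\E[(X^2+Y^2)^{p/2}]>\E[|X|^p+|Y|^p].
$$
The last inequality is strict because $XY\ne0$ with positive probability. The continuous function $\cL h_p$ is thus negative on the unit sphere, and $\lambda(p)<0$.

\vip
{\it Step 2.} Assume now that $p_A=\infty$. We normalize $h_p$ so that its maximum on the unit sphere is $1$. Then $N_p=h_p^{1/p}$ is a $1$-Lipschitz norm. Along a sequence $p\to\infty$, it converges locally uniformly to a seminorm $N$, whose maximum on the unit sphere is $1$.

By convexity, $\E[h_p(k_+)]\ge h_p(\E[k_+])=\cos^{2p}(\theta/2)h_p(k)$. By dominated convergence, $q_p=\langle1-\cos^{2p}(\theta/2)\rangle$ is $o(p)$. Since $\cL h_p\le0$, for every $\eta\in(0,\pi/2]$,
\begin{equation}\label{big}
A^*k\cdot\nabla h_p(k)+\big\langle\indiq_{\{\theta>\eta\}}\big(h_p(k_+)-h_p(k)\big)\big\rangle\le q_ph_p(k).
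\end{equation}
With $\eta=\pi/2$, this gives $N_p(e^{tA^*}k)\le e^{tq_p/p}N_p(k)$. Hence $N(e^{tA^*}k)\le N(k)$ for all $t\ge0$.

\vip
{\it Step 3.} For $|k|=1$ and $\eta$ fixed, \eqref{big} also gives $\langle\indiq_{\{\theta>\eta\}}N_p(k_+)^p\rangle\le C_\eta\,p\,N_p(k)^{p-1}$. We take $p$-th roots and let $p\to\infty$, then $\eta\to0$. Since $b>0$, we find that $N(k_+)\le N(k)$ for every angle and every point of the circle.

In other words, $N(k')\cos\vartheta\le N(k)$ whenever two unit vectors $k,k'$ make an angle $\vartheta\le\pi/4$. Cutting an arc of length $\vartheta$ into $n$ pieces and using that $\cos^n(\vartheta/n)\to1$, we conclude that $N(k)=|k|$. Step 2 then shows that $A+A^*\le0$. But $\Tr((A+A^*)\Sigma)=\Tr(\cT\Sigma)=0$ and $\Sigma$ is positive definite. Thus $A+A^*=0$, which means $A+A^*=2\beta\Id$ for the original matrix.
\end{proof}

\section{The velocity of a typical particle}\label{secspeed}

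\begin{proof}[Proof of Theorem \ref{mr3}-(i)]
For $c>\beta_*$, there are $p\in(0,2]$, $h\in\cC_p$ and $\ell<pc$ with $\cL h\le\ell h$. We have $|1-\hat f_0(k)|\le\min(2,m_2(f_0)|k|^2)\le Ch(k)$. Lemma \ref{comp}-(i), with $g_t=\delta_0$, gives $|1-\hat f_t(e^{-ct}k)|\le Ce^{(\ell-pc)t}h(k)$, which tends to $0$.
\end{proof}

The lower bound adapts the classical argument for the speed of a branching random walk \cite{bi1}. A duality takes care of the directions.

\begin{proof}[Proof of Theorem \ref{mr3}-(ii)]
After replacing $A$ by $A-c\Id$ with $c<\beta_*$, it suffices to show the following: if $\beta_*>0$, then $e^{\e t}|V_t|\to\infty$ in probability for every $\e>0$. We have $\lambda(p)\ge p\beta_*$ on $(0,2]$, and $\liminf_{p\to0}\lambda(p)\geq B>0$ by Lemma \ref{lam}-(i). So $\lambda_0=\inf_{(0,2]}\lambda>0$. We put $\psi(x)=\min(1,x^2)$, which satisfies $\psi(xy)\ge\psi(x)\psi(y)$.

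\vip
{\it Step 1.} Let $\check M_t$ be defined like $M_t$, with $A$ in place of $A^*$. For $F:\rr\to[0,\infty)$ and $v\in\rd$, let $F_v(k)=F(k\cdot v)$. Then $M_tF_v(k)=\check M_tF_k(v)$. Indeed, on the function $F(k\cdot v)$, the operator $\Gamma$ acts in the same way in $k$ and in $v$, because $k\cdot v^\theta$ and $k^\theta\cdot v$ have the same law. The two flows do too. Operators acting on different variables commute, and \eqref{dyson} is invariant under reversal of the order.

For $T>0$, let $m$ be the finite measure defined by $\int h\,dm=\int\check M_Th(v)dv$, where $dv$ is the uniform probability on the unit sphere. We have shown that
\begin{equation}\label{dual}
\int M_TF_v(k)\,dv=\int F(k\cdot w)m(dw).
\end{equation}
Let $\nu$ be the image of $m$ by $w\mapsto|w|$. It is carried by $(0,e^{\|A\|T}]$.

\vip
{\it Step 2.} We check that $\int y^p\nu(dy)\ge e^{\lambda_0T}/3$ for $p\in[0,2]$. By continuity, we may take $p>0$. Since $|k|^p=(p+1)\int|k\cdot v|^pdv$, \eqref{dual} gives $M_T|\cdot|^p\le e^{\ell T}|\cdot|^p$, where $\ell$ is defined by $e^{\ell T}=3\int y^p\nu(dy)$. The function $h=\int_0^Te^{-\ell t}M_t|\cdot|^pdt$ belongs to $\cC_p$, and
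$$
\cL h-\ell h=e^{-\ell T}M_T|\cdot|^p-|\cdot|^p\le0.
$$
Hence $\ell\ge\lambda(p)\ge\lambda_0$.

\vip
{\it Step 3.} For unit vectors $k$ and $w$, \eqref{circ} gives $\E[(k_+\cdot w)^2]\ge\frac18\sin^2\theta$. By homogeneity, $\langle\psi(k_+\cdot w)\rangle\ge\frac\kappa2\psi(|k||w|)$ for all $k,w$. Keeping only the term $j=1$ in \eqref{dyson}, we find $M_1\psi_w(k)\ge c_0\psi(|k||w|)$, where $c_0>0$ depends only on $A$ and $b$.

Since $\psi(r|k|)\ge\int\psi(rk\cdot v)dv$, this and \eqref{dual} show that for all $r>0$,
$$
M_{T+1}[\psi(r|\cdot|)](k)\ge c_0\int\psi(r|k|y)\nu(dy).
$$
Iterating, we get $M_{n(T+1)}[\psi(|\cdot|)](k)\ge J_n\psi(|k|)$, where
$$
J_n=c_0^n\int\psi(y_1\cdots y_n)\nu(dy_1)\cdots\nu(dy_n).
$$

{\it Step 4.} We now show that $J_n\to\infty$ for a suitable $T$. By Step 2, we can fix $T$ such that $Z(p)=c_0\int y^p\nu(dy)\ge2$ on $[0,2]$. Let $p_0$ minimize $Z$ on $[0,2]$. Let $\Xi_n$ be a sum of $n$ independent copies of $\log y$, under the probability $c_0y^{p_0}\nu(dy)/Z(p_0)$.

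The mean $\bar x=\E[\Xi_1]=Z'(p_0)/Z(p_0)$ is zero if $p_0\in(0,2)$, nonnegative if $p_0=0$ and nonpositive if $p_0=2$. It is finite in each case. The function $\chi(x)=\min(0,2x)-p_0x$ is $2$-Lipschitz and vanishes at $n\bar x$. By Jensen's inequality and the law of large numbers,
$$
J_n=Z(p_0)^n\,\E[e^{\chi(\Xi_n)}]\ge2^n\exp\big(-2\E[|\Xi_n-n\bar x|]\big)=2^ne^{-o(n)}.
$$

{\it Step 5.} By Steps 3 and 4, there is $\tau>0$ such that $X=\sum_j\psi(|k_j(\tau)|)$ satisfies $\E[X]\ge2\psi(|k|)$ for all $k$. Also, $X\le e^{2\|A\|\tau}Y_\tau\psi(|k|)$, so that $\E[X^2]\le C\psi(|k|)$. For all small $\delta>0$ and all $k$, it follows that
$$
\E[e^{-\delta X}]\le1-2\delta\psi(|k|)+C\delta^2\psi(|k|)\le e^{-\delta\psi(|k|)}.
$$
Since $f_0$ has a density, $|\hat f_0(k)|\le e^{-\delta\psi(|k|)}$ for $\delta$ small. By \eqref{tree} and induction, $\hat f_{n\tau}$ satisfies the same bound for all $n$.

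Fix $k\ne0$ and $s>0$. Let $\rho$ be the infimum of the moduli of the labels up to time $s+\tau$, which is a.s. positive. Each $t\ge s$ can be written $t=n\tau+s'$ with $s'\in[s,s+\tau)$. By \eqref{tree} and homogeneity,
$$
|\hat f_t(e^{\e t}k)|\le\E\big[\exp\big(-\delta Y_s\psi(e^{\e t}\rho)\big)\big].
$$
Letting $t\to\infty$ and then $s\to\infty$, we obtain $\hat f_t(e^{\e t}k)\to0$. Integrating in $k$ against a standard Gaussian law gives $\E[\exp(-e^{2\e t}|V_t|^2/2)]\to0$, as desired.
\end{proof}

\section{Simple shear}\label{secshear}

\begin{proof}[Proof of Theorem \ref{mr4}]
{\it Step 1.} With $y=2\beta+3\kappa$, \eqref{pf} reads $y\Sigma=A\Sigma+\Sigma A^*+\kappa\Id$. The entries $(2,2)$ and $(1,2)$ give $y\Sigma_{22}=\kappa$ and $y\Sigma_{12}=K\Sigma_{22}$, and the trace gives $\beta=K\Sigma_{12}$. Thus $\beta y^2=\kappa K^2$. In particular $\beta>0$, and $\beta\sim(\kappa K^2/4)^{1/3}$ as $K\to\infty$.

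\vip
{\it Step 2.} Since $A+A^*$ is not a multiple of $\Id$, Theorem \ref{mr2}-(iii) gives $p_A<\infty$. We have $a_+=K/2$ and $\gamma(4)=-2\kappa$. In the proof of Lemma \ref{lam}-(i), the bound $\cL|\cdot|^4\le(2K-2\kappa)|\cdot|^4$ is an equality only at the vectors $k$ parallel to $e_1+e_2$. If $K<\kappa+2\beta$, then $\lambda(4)<4\beta$ and $p_A>4$.

If $K=\kappa+2\beta$, we take $h(k)=|k|^4+\e(k_1^2-k_2^2)|k|^2$. The added function $g=(k_1^2-k_2^2)|k|^2$ is odd under the exchange of $k_1$ and $k_2$. So $g$ and its collision term vanish at $k=\pm(e_1+e_2)/\sqrt2$, where $\cL g=-2Kk_1k_2=-K$. For $\e>0$ small, $\cL h-4\beta h$ is thus negative near these two points, and also on the rest of the unit sphere. Again $\lambda(4)<4\beta$. This proves (i).

\vip
{\it Step 3.} For $L\ge1$, consider the norm $N(k)=(L^2k_1^2+k_2^2+k_3^2)^{1/2}$. Since $A^*k=Kk_1e_2$,
$$
A^*k\cdot\nabla N(k)=\frac{Kk_1k_2}{N(k)}\le\frac K{2L}N(k).
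$$
Next, $N(k_-)\le L|k_-|\le L\sin(\theta/2)N(k)$. For $p\le1$, we also have $N(k_+)^p\le N(k)^p+N(k_-)^p$. Using $h=N^p$, we get
$$
\lambda(p)\le\frac{pK}{2L}+2L^p\big\langle\sin^p(\theta/2)\big\rangle.
$$
The choice $L=K^{1/(1+p)}$ gives the bound in (ii). With $p=1$, we find $\beta_*\le CK^{1/2}$. By Step 1, this is smaller than $\beta$ for $K$ large. Lemma \ref{lam}-(iii) then gives $p_A=2$, and Theorem \ref{mr2}-(ii) applies.
\end{proof}

\end{document}
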